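# Heat transfer in weakly coupled chains of rotors with noise at the ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of $N$ rotors with coupling $\varepsilon$, whose first and last rotors are attached to Langevin heat baths. This is a stochastic perturbation of an integrable system in which the noise is so degenerate that the averaged equation shows no transport. We find the time scale on which transport occurs. For large fixed $N$ and $\varepsilon\to0$, the time needed for a unit of heat to cross the chain in equilibrium lies between
$$\varepsilon^{-c\sqrt N}\qquad\text{and}\qquad \varepsilon^{-C\sqrt N},$$
where $c$ and $C$ are absolute constants. The Green–Kubo conductance is at least $\varepsilon^{C\sqrt N}$, although in unit time the noise reaches the middle of the chain only with an amplitude of about $\varepsilon^{N/2}$. The lower bound comes from Arnold diffusion, driven by about $\sqrt N$ chaotic triples of rotors.

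## 1. Introduction

### 1.1. Setting and problems

The aim of this paper is to find how long it takes energy to pass through a nearly integrable chain when noise acts only on its ends. On $\mathbb T^N\times\mathbb R^N=\{x=(q,p)\}$ consider the Hamiltonian
$$H=\tfrac12\sum_{j=1}^Np_j^2+\varepsilon\sum_{j=1}^{N-1}\cos(q_{j+1}-q_j)$$
and the system
$$dq_j=p_j\,dt,\qquad dp_j=-\partial_{q_j}H\,dt+\mathbf 1_{j\in\{1,N\}}\big(-\gamma p_j\,dt+\sqrt{2\gamma}\,d\beta_j\big). \tag{1.1}$$
Here $\beta_1,\beta_N$ are independent Wiener processes and $\varepsilon\le\gamma\le1$. The sign of the coupling can be changed by shifting $q_j$ by $j\pi$. The Gibbs probability measure $\mu\propto e^{-H}dx$ is stationary, and $X(t)$ denotes the stationary solution with this law.

Put $n=\lfloor N/2\rfloor$, and let $H_-$ be the energy of the sites $1,\dots,n$ and of the bonds between them. Along the Hamiltonian flow $\dot H_-=-J$, where $J=\varepsilon p_n\sin(q_{n+1}-q_n)$. The heat that has crossed the middle of the chain by time $t$ is
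$$Q(t)=\int_0^tJ(X(s))\,ds .$$

For $\gamma=\varepsilon$, system (1.1) has the form studied by Huang, Kuksin and Piatnitski [HKP]. They prove that under a non-degenerate noise the actions follow an averaged equation on the time scale $\varepsilon^{-1}$. In Example 6.3 they point out that the chains considered by physicists are forced only at the ends, and that their method does not cover these. For (1.1) the difficulty is not only technical. The averaged equation keeps $p_2,\dots,p_{N-1}$ constant, so the first problem is to find the right time scale. We measure it, and the rate of transport, by
$$t_N(\varepsilon)=\inf\{t:\mathbf E\,Q(t)^2\ge1\},\qquad \varkappa_N(\varepsilon)=\liminf_{t\to\infty}\frac{\mathbf E\,Q(t)^2}{2t}.$$
The second quantity is the Green–Kubo conductance of the chain.

### 1.2. The results

Let $N\ge N_0$, where $N_0$ is an absolute constant, and let $\varepsilon\le\varepsilon_0(N)$. Our main result is Theorem 7.2. It states that, uniformly in $\gamma\in[\varepsilon,1]$,
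$$\mathbf E\,Q(t)^2\ \ge\ \varepsilon^{11\sqrt N}\,t\qquad\text{for all } t\ge1. \tag{1.2}$$
In the other direction, Theorem 2.3 states that
$$\mathbf E\,Q(t)^2\le C_N\sqrt\varepsilon\qquad\text{for } t\le\varepsilon^{-\sqrt N/150}. \tag{1.3}$$
Hence the order $\sqrt N$ of the exponent in (1.2) is optimal, and
$$\varepsilon^{-\sqrt N/150}\le t_N(\varepsilon)\le\varepsilon^{-11\sqrt N},\qquad \varkappa_N(\varepsilon)\ge\tfrac12\varepsilon^{11\sqrt N}. \tag{1.4}$$

In unit time the noise moves a site at distance $j$ from the baths by $O(\varepsilon^j)$. Direct hypoelliptic estimates therefore lead to exponents linear in $N$, and a localized chain would have a conductance of size $\varepsilon^{cN}$. By (1.4) the rotor chain conducts much better than that.

The closest rigorous work is that of De Roeck and Huveneers [DH]. For every $l$ they write the current as the time derivative of a local function plus $O(\varepsilon^l)$, and they deduce that transport in the infinite chain is invisible to all orders of perturbation theory. Estimate (1.3) is a quantitative, boundary-driven form of their result. They also ask for a non-vanishing contribution to transport on longer time scales. Estimate (1.2) gives one for finite chains. Its proof also shows that the range of their local function must grow at least like $l^2$ (Corollary 7.3).

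Transport in weakly coupled chains has been derived when every site has its own noise [LO] or is itself uniformly hyperbolic [DL]. For rotors with boundary forcing or damping, see [CEP, CEW] on steady states of short chains and on slow dissipation at high energy. Individual orbits that carry energy along a pendulum lattice are constructed in [KLS].

Basko [B] argued on physical grounds that weakly chaotic chains conduct because rare resonant triples act as stochastic pumps in the sense of [C]. He also noted an analogy with variable-range hopping. For rotors this picture is discussed in [H]. To our knowledge, (1.2) is the first rigorous lower bound on a transport coefficient obtained from this mechanism, and the law (1.4) is new.

We do not prove an upper bound for $\varkappa_N$ itself, and we do not identify a limiting equation on the time scale $t_N$. The numerical constants are not optimized.

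*On the proofs.* Two resonant rotors at distance $r$ interact with strength $\varepsilon^r$. To join the two baths by such links one needs about $N/r$ resonances, and this event has probability $\varepsilon^{cN/r}$. The two costs balance at $r=\sqrt N$. Section 2 turns this observation into (1.3).

For (1.2) we show that a small heat flux produces an approximate integral $F$. This function does not feel the right bath, but it changes when the left bath supplies energy. A priori it is continuous in the bulk only at the scale $\sigma=\varepsilon^N$. We place about $\sqrt N$ resonant triples along the chain and put each on a horseshoe of almost full dimension. Hyperbolicity amplifies $\sigma$ to order one, while the $\sigma$-neighbourhood of the horseshoes has relative measure larger than $\varepsilon$. A quantitative Hopf argument then shows that $F$ is almost invariant under the scattering maps of the horseshoes (Section 5). These maps generate enough motions to make $F$ almost constant (Section 6), which is a contradiction.

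Horseshoes of almost full dimension go back to Duarte [D], and ours are built in the anti-integrable limit [AA]. Normally hyperbolic laminations were used for Arnold diffusion in [KZZ]. The use of scattering maps as controls, and of their brackets, is known from [GLS, P]; see also [NP].

*Notation.* Throughout, $r=\lceil\sqrt N\rceil$, $N$ is large and $\varepsilon$ is small in terms of $N$. Constants may depend on $N$, but not on $\varepsilon$, $\gamma$ or the function $f$ of Section 3. The flow of $H$ is $\Phi_H^t$, the derivative of $u$ along it is $\{H,u\}$, and $X_W$ is the Hamiltonian vector field of $W$. We put $d(j)=\min(j-1,N-j)$. Vectors carry the maximum norm, and $\operatorname{av}$ denotes an average with respect to Lebesgue measure.

## 2. Freezing of the heat flux

Put $w=\varepsilon^{1/4}$. Let $\mathcal V$ be the set of non-zero $k\in\mathbb Z^N$ with $\sum|k_j|\le2r$ whose support has diameter at most $r$. Call a site $j$ *inner* if $d(j)>r$. We begin with the cut-off normal form of [DH].

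**Lemma 2.1.** *There are functions $\tilde p_j=p_j+O(w)$ and $c_k$, $k\in\mathcal V$, such that $c_k=0$ where $|k\cdot p|>w$, and along solutions of (1.1)*
$$\frac d{dt}\tilde p_j=\sum_{k\in\mathcal V}k_jc_k+O(\varepsilon^{1+r/2})\qquad\text{for inner } j .$$

*Proof.* Say that a function has type $(l,s)$ if it is a finite sum of terms $c(p)e^{ik\cdot q}$ with the following properties: each term depends only on the sites of an interval of at most $l$ bonds, $\sum|k_j|\le2l$, and $|\partial^\alpha c|\le C_\alpha w^{s-|\alpha|}$. The bracket of functions of types $(l,s)$ and $(l',s')$ has type $(l+l',s+s'-1)$. The potential $V=\sum\cos(q_{j+1}-q_j)$ has type $(1,0)$.

Take an even smooth function $\phi$, equal to $1$ near $0$ and supported in $[-1,1]$. Apply Lie's method with $(1-\phi(k\cdot p/w))/(k\cdot p)$ in place of $1/(k\cdot p)$. By induction this gives $\chi=\sum_{l\le r}\varepsilon^l\chi_l$ and $Z=\sum_{l\le r}\varepsilon^lZ_l$, with $\chi_l$ of type $(l,1-2l)$ and $Z_l$ of type $(l,2-2l)$, such that
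$$H=e^{\operatorname{ad}\chi}\big(\tfrac12\textstyle\sum p_j^2+Z\big)\mod\varepsilon^{r+1}.$$
This is an identity of formal series in $\varepsilon$ with $w$ fixed. Each harmonic $k\ne0$ of $Z$ is supported in $\{|k\cdot p|\le w\}$.

Let $\tilde p_j$ be $e^{\operatorname{ad}\chi}p_j$ truncated at order $r$. Its term of order $l$ has type $(l,1-2l)$ and involves only sites within distance $l$ of $j$. So for inner $j$ its time derivative is $\{H,\tilde p_j\}$. Up to order $r$ this equals $e^{\operatorname{ad}\chi}\{Z,p_j\}$. The latter has the form $\sum k_jc_k$, because differential operators do not enlarge supports. The only remaining term is $O(\varepsilon^{r+1}w^{-2r})$. ∎

Fix $t\le\varepsilon^{-r/2}$ and put $M=\lfloor\sqrt N/7\rfloor$. Choose constants $R_1\gg R_2\gg\dots\gg R_{|\mathcal V|+2}\gg1$, and let $R=2rR_1+1$. Let $\mathcal B$ be the event that at some time in $[0,t]$ there are $M$ linearly independent vectors $k\in\mathcal V$, supported in $[2,N-1]$, with $|k\cdot p|\le Rw$. For such $k$, the quantity $k\cdot p$ changes by $O(\varepsilon)$ in unit time. Since $p$ is a standard Gaussian vector at each time,
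$$\mathbf P(\mathcal B)\le C(1+t)w^M. \tag{2.1}$$

**Lemma 2.2.** *Outside $\mathcal B$, for every $j\in[N/3,2N/3]$, the oscillation of $p_j$ on $[0,t]$ is at most $R_1w$.*

*Proof.* Suppose that this fails for some $j$. A *chain* is a sequence of vectors in $\mathcal V$ whose consecutive supports intersect. A chain joining $j$ to a non-inner site contains $M$ vectors supported in $[2,N-1]$ with distinct leftmost, or distinct rightmost, sites. These vectors are independent. So outside $\mathcal B$ no such chain satisfies $|k\cdot p|\le R_1w$ for all its members at one time.

We construct time intervals $[0,t]=I_1\supset I_2\supset\cdots$ and sites $j=j_1,j_2,\dots$ such that:

1. the oscillation of $p_{j_i}$ on $I_i$ is at least $R_iw/(4r)$;
2. $j_i$ is joined to $j$ by a chain with $|k\cdot p|\le R_1w$ on $I_i$;
3. at least $i-1$ vectors of $\mathcal V$ satisfy $|k\cdot p|>w$ throughout $I_i$.

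Given $I_i$, call $k$ *active* if $|k\cdot p|\le w$ somewhere on $I_i$. Call it *persistent* if in addition $|k\cdot p|\le R_{i+1}w$ throughout $I_i$. Let $S$ consist of $j_i$ and the sites joined to it by chains of persistent vectors. By the first paragraph, all sites of $S$ are inner.

Suppose that every active vector whose support meets $S$ is persistent. These vectors are then supported in $S$; let $L\subset\mathbb R^S$ be their span. The projection of $p|_S$ to $L$ is $O(R_{i+1}w)$. By Lemma 2.1 its projection to $L^\perp$ oscillates by $O(w)$. This contradicts property 1.

Hence some active, non-persistent $k$ meets $S$. Take $I_{i+1}\subset I_i$ on which the range of $|k\cdot p|$ is exactly $[R_{i+1}w/2,R_{i+1}w]$. Some site $j_{i+1}$ in the support of $k$ has property 1. Properties 2 and 3 also hold, since $k$ was active on $I_i$ and is not active on $I_{i+1}$. For $i=|\mathcal V|+2$, property 3 is impossible. ∎

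**Theorem 2.3.** *Estimate (1.3) holds.*

*Proof.* Work outside $\mathcal B$ and put $Y=1+|p(0)|$. The middle third of the chain contains $M$ disjoint windows of $2r+2$ sites. One of them supports no $k\in\mathcal V$ with $|k\cdot p(0)|\le Rw$. By Lemma 2.2, every $k\in\mathcal V$ supported in that window satisfies $|k\cdot p|\ge w$ on $[0,t]$.

Let $J'$ be the current through the central bond of this window. Solve successively
$$p\cdot\partial_qu_1=J',\qquad p\cdot\partial_qu_{l+1}=-\varepsilon\{V,u_l\}\quad(l<r).$$
The right-hand sides are odd in $q$, so they have no zero harmonic, and the $u_l$ are even. As before, $u_l=O(Y\varepsilon^lw^{1-2l})$. Thus
$$J'=\{H,u_1+\dots+u_r\}+O(Y\varepsilon^{1+r/2}),$$
and $\int_0^tJ'\,ds=O(Yw)$. This integral differs from $Q(t)$ by the change of the energy stored between the two bonds, which is $O(Yw)$ by Lemma 2.2.

On $\mathcal B$ we use $\mathbf E\,Q(t)^4\le C\varepsilon^4t^4$ and (2.1). Altogether
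$$\mathbf E\,Q(t)^2\le Cw^2+C\varepsilon^2t^2\big((1+t)w^M\big)^{1/2}.$$
This is $O(\sqrt\varepsilon)$ for $t\le\varepsilon^{-M/20}$, and $M/20\ge\sqrt N/150$. ∎

## 3. Approximate integrals

For $f\in L^1(\mu)$ define
$$\mathfrak d(f)=\sup_{1\le t\le2}\mathbf E\,\big|f(X(t))-f(X(0))+Q(t)\big| .$$
Our goal in Sections 3–6 is a lower bound for $\mathfrak d(f)$ that is uniform in $f$. Averaging $f$ over simultaneous rotations of all angles does not increase $\mathfrak d(f)$, so we assume that $f$ is invariant under them. Put
$$F=f-H_-,\qquad \mathfrak d_0=\mathfrak d(f)+\varepsilon^{N/3}.$$

Let $\mathcal C$ be a compact subset of $\{x:p_j\ne p_{j+1}\text{ for all }j\}$. The noise is used only through the following lemma, proved in Appendix A.

**Lemma 3.1.** *There is $c>0$ such that the box $\mathfrak B=\{y\in(\mathbb R^2)^N:|y_j|\le c\sqrt\gamma\,\varepsilon^{d(j)}\}$ has the following property. For $x\in\mathcal C$, $t\in[1,2]$ and Borel $B\subset\mathfrak B$,*
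$$\mathbf P_x\Big\{X(t)-\Phi_H^tx\in B,\ \ |Q(t)-H_-(x)+H_-(\Phi_H^tx)|\le C\varepsilon^n\Big\}\ge c\,|B|/|\mathfrak B| .$$

**Lemma 3.2.** *(i) $\|F\circ\Phi_H^t-F\|_{L^1(\mathcal C)}\le C\mathfrak d_0$ for $t\in[1,2]$.*

*(ii) If a volume-preserving diffeomorphism $g$ moves each $(q_j,p_j)$ by $O(\varepsilon^{d(j)+1})$, then $\|f\circ g-f\|_{L^1(\mathcal C)}\le C\mathfrak d_0$.*

*Proof.* Apply Lemma 3.1 on a neighbourhood of $\mathcal C$, where the density of $\mu$ is bounded below. We get
$$\int\operatorname{av}_{y\in\mathfrak B}\big|f(\Phi_H^tx+y)-H_-(\Phi_H^tx)-F(x)\big|\,dx\le C\mathfrak d_0. \tag{3.1}$$
Compare two values of $y$ and change variables. This shows that
$$\eta(x)=\operatorname{av}_{y\in\mathfrak B/2}|f(x+y)-f(x)|$$
has $L^1$-norm at most $C\mathfrak d_0$ near $\mathcal C$. Together with (3.1) this gives (i).

In (ii) we have $gx-x\in\mathfrak B/2$, since $\gamma\ge\varepsilon$. Averaging over the intersection of the two boxes centred at $x$ and $gx$ gives
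$$|f(gx)-f(x)|\le2^{2N}\big(\eta(x)+\eta(gx)\big). \tag{3.2}$$
Integration proves (ii). ∎

## 4. The effective Hamiltonian

### 4.1. Pumps

A *pump* is a system of three rotors with Hamiltonian
$$\tfrac12(P_1^2+P_2^2+P_3^2)+A\cos(q_1-q_2)+B\cos(q_2-q_3)=\tfrac16\Pi^2+E. \tag{4.1}$$
Here $\Pi=P_1+P_2+P_3$, and $E$ is the energy of the relative motion, which has two degrees of freedom. The next lemma is proved in Appendix B.

**Lemma 4.1.** *For each $\kappa>0$ there are a non-empty open set of pairs $A,B>0$, a closed interval $\mathcal E$, a finite alphabet $\Sigma\ni0,1$, and numbers $\lambda,T_+>0$ with the following properties.*

*(i) For $E\in\mathcal E$ the relative motion has a locally maximal hyperbolic set that is a suspension over the full shift $\Sigma^{\mathbb Z}$. The symbols correspond to disjoint pieces of a cross-section, and the sets for different $E$ are continuations of one another.*

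*(ii) On these sets the return times are at most $T_+$, the derivative of the time-$t$ map is $O(e^{\lambda|t|})$, and*
$$\log|\Sigma|\ge(1-\kappa)\lambda T_+ .$$

*(iii) The period $T(E)$ of the orbit coded by the zero word satisfies $T'\ne0$. On this orbit $q_1-q_2$ and $q_2-q_3$ are not constant.*

We use it with $\kappa=N^{-2}$.

### 4.2. The resonant configuration

We select *units* in the chain, from left to right, as follows:
$$\text{relay }0,\ \text{pump }1,\ \text{relay }1,\ \dots,\ \text{pump }m,\ \text{relay }m,\ \text{handle}.$$
The relays and the handle are single sites, and the handle is the site $N$. A pump consists of three sites $j,j+2,j+4$. Neighbouring units are at distance exactly $r$. We take $m=\lfloor(N-r-1)/(2r+4)\rfloor$, so that $m\le\sqrt N/2$ and relay $0$ is a site $j_0\le2r+4$.

The $4m+2$ sites of the units are called *resonant*, and the others *passive*. Define $\omega\in\mathbb R^N$ by $\omega_j=1$ at resonant sites and $\omega_j=1+\Delta_j$ at passive ones. We choose the $\Delta_j$ rationally independent, and such that in each pump
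$$A=(2\Delta_{j+1}^2)^{-1},\qquad B=(2\Delta_{j+3}^2)^{-1}$$
lie in the open set of Lemma 4.1.

**Lemma 4.2.** *For $p$ in a fixed ball about $\omega$ there is a symplectic map $\Psi=\mathrm{id}+O(\varepsilon)$ such that*
$$H\circ\Psi=\tfrac12\sum p_j^2+\sum_{l=2}^N\varepsilon^lZ_l+O(\varepsilon^{N+1}), \tag{4.2}$$
*with estimates in every $C^k$. It commutes with simultaneous rotations, and $\partial\Psi_j/\partial x_i=O(\varepsilon^{|i-j|})$.*

*The $Z_l$ do not depend on the passive angles. They are sums of rotation-invariant terms, each involving an interval of at most $l$ bonds. If $i<j$ are consecutive resonant sites, the part of $Z_{j-i}$ that involves both of them equals, at $p=\omega$,*
$$\cos(q_j-q_i)\prod_{i<l<j}(2\Delta_l^2)^{-1}. \tag{4.3}$$

*Proof.* Give each bond its own coupling $\varepsilon_b$. By Lie's method remove, order by order, all harmonics with $k\cdot\omega\ne0$. Let $\Psi$ be the time-one map of the resulting generator.

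Functions of disjoint sets of sites commute. Hence every term carries a monomial in the $\varepsilon_b$ whose bonds form an interval, and it depends only on the sites of this interval. Its harmonic $k$ is a sum of bond vectors $\pm(\mathbf e_b-\mathbf e_{b-1})$, one for each factor of the monomial. In particular $\sum k_j=0$, so $k\cdot\omega=0$ exactly when $k$ vanishes at all passive sites. This proves everything except (4.3).

For (4.3), number the sites of the gap $0,\dots,l$, keep only its $l$ bonds, and calculate modulo all $\varepsilon_b^2$. The only resonant terms are then $\varepsilon_1\cdots\varepsilon_l\,e^{\pm i(q_l-q_0)}$. Take the image under $\Psi$ of a solution of the normal form with $p(0)=\omega$. Below the top degree, $q_j-\theta_j$ is a trigonometric polynomial in the phases $\theta_i=\theta_i(0)+\omega_it$.

Let $y_j$ be the coefficient of $\varepsilon_1\cdots\varepsilon_j\,e^{i(\theta_j-\theta_0)}$ in $\dot p_j$. It comes only from the force $\varepsilon_j\sin(q_j-q_{j-1})$. For $j<l$, the same coefficient in $q_j$ is $-y_j/\Delta_j^2$. Expanding the force, we get
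$$y_1=-i/2,\qquad y_{j+1}=y_j/(2\Delta_j^2).$$
The harmonic $e^{i(\theta_l-\theta_0)}$ is constant in time, so it does not occur in the time derivative of a trigonometric polynomial. Thus $y_l$ is the coefficient of this harmonic in $-\partial_{q_l}Z_l$. This is (4.3). ∎

In the truncated normal form the passive momenta $I$ are parameters. We take $I$ random, uniformly distributed in the cube of radius $|\log\varepsilon|^{-2}$ about $(1+\Delta_j)$. At resonant sites we put $p_j=1+\varepsilon P_j$, and we write $z=(q,P)$ for the $8m+4$ resonant variables.

In time $1/\varepsilon$ the truncated normal form moves $z$ by a simultaneous rotation composed with $\Phi^1$. Here $\Phi^t$ is the flow of
$$K=\tfrac12\sum P_j^2+\sum_l\varepsilon^{l-2}Z_l=K_0+aK_1,\qquad a=\varepsilon^{r-2}.$$
The function $K_0$ collects the terms that involve at most one unit. So it is a sum of rotation-invariant Hamiltonians of the separate units.

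By Lemma 4.2, up to an additive constant and on compact sets,
$$K_0=K_*+O(|\log\varepsilon|^{-2}),\qquad K_1=K_1^*+O(|\log\varepsilon|^{-2})\quad\text{in every }C^k. \tag{4.4}$$
Here $K_*$ is the sum of (4.1) over the pumps and of $P^2/2$ over the other units. The function $K_1^*$ is a sum of terms $c\cos(q-q')$ with $c>0$, one for each gap between neighbouring units.

### 4.3. The reduced integral

Let $\bar F(z)$ be the average of $F\circ\Psi$ over the passive angles; it depends on $I$. Put $\sigma=\varepsilon^N$ and $F_\sigma(z)=\operatorname{av}_{|v|\le\sigma}\bar F(z+v)$. For a large fixed $P_*$ define
$$\|v\|_*=\mathbf E\int_{|P|\le P_*}\ \sup_{|z'-z|\le\sigma}|v(z')|\,dz,\qquad \mathfrak d_1=\varepsilon^{-(4m+2r+7)}\mathfrak d_0 .$$

A *right kick* is a compactly supported Hamiltonian diffeomorphism of the four variables of relay $m$ and the handle. The *left kick by $h$* adds $h$ to the momentum $P$ of relay $0$. Kicks do not depend on $\varepsilon$, and constants may depend on the kick.

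**Lemma 4.3.** *The following functions have $\|\cdot\|_*$-norm at most $C\mathfrak d_1$:*

*(i) $F_\sigma\circ\Phi^1-F_\sigma$ and $\sup_{|v|\le\sigma}|F_\sigma(\cdot+v)-F_\sigma|$;*

*(ii) $F_\sigma\circ g-F_\sigma$, for a right kick $g$;*

*(iii) $F_\sigma\circ g-F_\sigma+\varepsilon h-R_h$, for the left kick $g$ by $h$ and a suitable function $R_h=O(\varepsilon^2)$.*

*Proof.* We first prove the corresponding $L^1$-bounds for $\bar F$. We conjugate each map by $\Psi$ and use Lemma 3.2.

Translations by $O(\sigma)$ are covered by Lemma 3.2(ii), and they change $H_-$ by $O(\sigma)$. Over bounded times, the flow of the truncated normal form differs from that of $H\circ\Psi$ by a volume-preserving map that is $O(\varepsilon^{N+1})$-close to the identity. So $\Phi^1$ requires $O(1/\varepsilon)$ applications of Lemma 3.2. The simultaneous rotation does not change $\bar F$.

Split a right kick into $O(\varepsilon^{-r-1})$ steps of size $\varepsilon^{r+1}$. By the bound on $\partial\Psi_j/\partial x_i$, each step moves site $j$ by $O(\varepsilon^{N-j+1})$, so Lemma 3.2(ii) applies. The whole kick changes $H_-\circ\Psi$ by $O(\varepsilon^{N-r-n})=O(\mathfrak d_0)$.

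Similarly, split the left kick into $O(\varepsilon^{-j_0})$ steps, each of which moves site $j$ by $O(\varepsilon^j)$. The whole kick changes $H_-\circ\Psi$ by $\varepsilon h+O(\varepsilon^2)$, because $p_{j_0}=1+O(\varepsilon)$.

In every case there are $O(\varepsilon^{-2r-4})$ steps. Passing from $p$ to $P$ costs a factor $\varepsilon^{-4m-2}$, and the density of $I$ is at most $\varepsilon^{-1}$. This gives the $L^1$-bounds $C\mathfrak d_1$ for $\bar F$.

Finally, let $g$ be a volume-preserving Lipschitz map. Then $|F_\sigma(gz)-F_\sigma(z)|$ is bounded by the average over $|y-z|\le\sigma$ of
$$|\bar F(gy)-\bar F(y)|+C\operatorname{av}_{|v|\le C\sigma}|\bar F(gy+v)-\bar F(gy)| .$$
Taking the supremum over a $\sigma$-cube only enlarges the region of averaging by a bounded factor. This gives (ii) and the first bound in (i). The other bounds follow in the same way. ∎

## 5. Invariant leaves and transitions

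### 5.1. The leaves

A *word* $s\in(\Sigma^{\mathbb Z})^m$ assigns a bi-infinite sequence to each pump. For one pump, let $\theta(t;s,E)\in\mathbb R^3$ be the solution with $\sum\theta_b=0$ that crosses the section at $t=0$ at the point coded by its sequence. Put
$$q_b=\psi+\theta_b(\tau;s,E),\qquad P_b=\Pi/3+\dot\theta_b(\tau;s,E),\qquad b=1,2,3 .$$
Together with the variables $(q,P)$ of the other units, these formulas define an immersion $\pi_s^*$ of a manifold $\mathcal Z$ of dimension $6m+4$. Here $\tau\in\mathbb R$ and $\psi\in\mathbb T$. The *actions* $E$, $\Pi$ and $P$ range over $\mathcal E$, $[-1,1]$ and $[-1,1]$.

The pairs $(\tau,E)$, $(\psi,\Pi)$, $(q,P)$ are canonical coordinates on $\mathcal Z$. The flow of $K_*$ is $\dot\tau=1$, $\dot\psi=\Pi/3$, $\dot q=P$.

The images of the $\pi_s^*$ are the leaves of a compact invariant lamination $\Gamma$. Along the leaves the derivative of the flow grows at most linearly. So $\Gamma$ is normally hyperbolic and satisfies the rate conditions of every order.

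We multiply each term of $K_0-K_*$ and of $K_1$ by cut-off functions of the actions of the units it involves. Then the boundary of the range of the actions is invariant, and $K_0$ is still a sum of rotation-invariant Hamiltonians of the units. Let $\mathcal Z^\circ\subset\mathcal Z$ be the open set where all cut-offs equal one. In the estimates for $F_\sigma$ we follow orbits from compact subsets of $\mathcal Z^\circ$ for times $O(|\log\varepsilon|)$ only. By (4.4) the flow changes their actions by $o(1)$, so they do not see the cut-offs.

We use the following standard facts on normally hyperbolic laminations [HPS, §§6–7], [F]. They hold for all such Hamiltonians close enough to $K_*$ in a sufficiently high $C^k$-norm.

- **(H1)** There are immersions $\pi_s$ of $\mathcal Z$, uniformly $C^3$-close to $\pi_s^*$ on pieces of leaves of unit size. Their images are invariant and consist of the orbits that stay near $\Gamma$ and follow the word $s$.
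- **(H2)** Each leaf has $C^3$ local stable and unstable manifolds. These are $C^3$-fibred by strong fibres, which contract at a uniform exponential rate in forward and backward time respectively.
- **(H3)** The bounds are uniform in $s$. On compact sets these objects are $C^3$ jointly with a parameter of the Hamiltonian. In this topology they depend continuously on the Hamiltonian and on $s$.

The leaves are symplectic by (H1), so the flow preserves their Liouville measure.

From now on the word is random and independent of $I$. For each pump, the symbols with numbers $|i|\le\ell=\lfloor\log|\log\varepsilon|\rfloor$ are $0$. All other symbols are independent and uniform in $\Sigma$. Thus $s$ tends to the zero word as $\varepsilon\to0$, uniformly in the random choices.

### 5.2. Transitions

We consider three kinds of pairs $(s',g)$:

- **(a)** $g=\mathrm{id}$, and $s'$ is $s$ with symbol number $0$ of pump $k$ replaced by $1$;
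- **(b)** $g=\mathrm{id}$, and $s'$ is $s$ with that symbol deleted;
- **(c)** $s'=s$, and $g$ is a kick or the identity.

Consider first the flow of $K_*$ and a point $y$ on the leaf of $s'$. Since $s'$ and $s$ have the same past, $y$ lies in the unstable fibre of a point $\pi_s^*(\zeta)$. They also have the same future, up to a shift in case (b), so $g(y)$ lies in the stable fibre of a point $\pi_s^*(\zeta')$. The points $\zeta,\zeta'$ are fixed by matching the symbols. In case (c) we have $\zeta'=g(\zeta)$. In cases (a) and (b), the map $\zeta\mapsto\zeta'$ shifts the coordinates $(\tau,\psi)$ of pump $k$ by functions of $E$.

The image under $g$ of the unstable fibre is transversal to the stable manifold of the leaf. By (H2), (H3) and the implicit function theorem, the construction persists for $K$ when $\zeta,\zeta'$ stay in compact subsets of $\mathcal Z^\circ$. We obtain a *transition map* $S:\zeta\mapsto\zeta'$ and a *connecting orbit*
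$$y_t(\zeta)=\Phi^ty\quad(t\le0),\qquad y_t(\zeta)=\Phi^tg(y)\quad(t\ge0).$$
At $t=0$ both values are allowed. We denote the three kinds of transition maps by $S_k$, $D_k$ and $S_g$.

The next lemma is the place where the large dimension of the horseshoes is used.

**Lemma 5.1.** *Let $\mathcal C\subset\mathcal Z^\circ$ be compact and $|t|\le C|\log\varepsilon|$. For every cube $B$ of side $\sigma$ in the $z$-space,*
$$\mathbf E_s\big|\{\zeta\in\mathcal C:y_t(\zeta)\in B\}\big|\le\varepsilon^{-1/2}\sigma^{8m+4}.$$

*Proof.* We write $\mathsf L$ for factors bounded by a power of $|\log\varepsilon|$.

**Step 1: a fixed word.** Let $t\ge0$; the other case is symmetric. The point $y_t(\zeta)$ lies in the stable fibre of $\Phi^t\pi_s(S\zeta)$, at bounded distance from it. These base points lie in at most $\mathsf L$ unit pieces of the leaf. Over each piece the projection along the fibres is Lipschitz.

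So the condition $y_t(\zeta)\in B$ confines the base point to $\mathsf L$ balls of radius $C\sigma$ in the leaf. The flow preserves the Liouville measure of the leaf, and $S$ is close to a fixed diffeomorphism. Hence the set of such $\zeta$ has measure at most $\mathsf L\sigma^{6m+4}$.

**Step 2: the words for which this set is non-empty.** Put $\lambda'=\lambda/(1-\kappa)$. By Lemma 4.1(ii), for a large fixed $t_0$ and small $\varepsilon$, the maps $\Phi^{\pm t_0}$ have local Lipschitz constant at most $e^{\lambda't_0}$ near $\Gamma$. Connecting orbits stay within $o(1)$ of $\Gamma$, and the kick is Lipschitz.

So two connecting orbits that lie in $B$ at time $t$ stay within a small fixed distance of each other for
$$|t'-t|\le|\log\sigma|/\lambda'-C .$$
During this time each pump reads the same block of symbols on both orbits. The block has length at least $2|\log\sigma|/(\lambda'T_+)-C$.

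Thus $s'$ contains prescribed blocks, at one of at most $\mathsf L$ possible positions. All but $O(\ell)$ of their symbols are independent and uniform. By Lemma 4.1(ii), the probability of this event is at most $\mathsf L\sigma^{2m(1-\kappa)^2}$.

The product of the two bounds is at most $\mathsf L\sigma^{8m+4}\sigma^{-4m\kappa}$, and $\sigma^{-4m\kappa}=\varepsilon^{-4m/N}$. ∎

Define the random function $u=F_\sigma\circ\pi_s$ on $\mathcal Z^\circ$.

**Lemma 5.2.** *Let $S$ be $S_k$, $D_k$, or $S_g$ for a right kick $g$. On compact sets,*
$$\mathbf E\int|u\circ S-u|\,d\zeta\le C\varepsilon^{-1}\mathfrak d_1 .$$
*For the left kick $g$ by $h$,*
$$\mathbf E\int|u\circ S_g-u+\varepsilon h|\,d\zeta\le C\varepsilon^{-1}\mathfrak d_1+C\varepsilon^2 . \tag{5.1}$$

*Proof.* Let $v$ be a function of $z$ and $I$. Summing Lemma 5.1 over a grid of cubes gives
$$\mathbf E\int|v(y_t(\zeta))|\,d\zeta\le C\varepsilon^{-1/2}\|v\|_* . \tag{5.2}$$
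This includes orbits on the leaf itself, which correspond to case (c) with $g=\mathrm{id}$.

By (H2) there is an integer $t_1=O(|\log\varepsilon|)$ such that $y_{-t_1}(\zeta)$ is $\sigma$-close to $\Phi^{-t_1}\pi_s(\zeta)$, and $y_{t_1}(\zeta)$ is $\sigma$-close to $\Phi^{t_1}\pi_s(S\zeta)$. Follow the path
$$\pi_s(\zeta)\to\Phi^{-t_1}\pi_s(\zeta)\to y_{-t_1}(\zeta)\to y_{t_1}(\zeta)\to\Phi^{t_1}\pi_s(S\zeta)\to\pi_s(S\zeta).$$
It consists of $4t_1$ unit steps of the flow, two jumps of length at most $\sigma$, and the kick. Estimate the increment of $F_\sigma$ at each step by (5.2) and Lemma 4.3. On the last part of the path, first change variables from $\zeta$ to $S\zeta$. Summing the increments proves the lemma. ∎

## 6. Attainable maps

Put
$$\mathfrak d_2=a^{-1}\varepsilon^{-1}\mathfrak d_1=\varepsilon^{-(4m+3r+6)}\mathfrak d_0 .$$

**Definition 6.1.** Let $g$ be a diffeomorphism between open subsets of $\mathcal Z^\circ$, independent of $\varepsilon$. It is *attainable* if for every compact set $\mathcal C$ in its domain and every $\eta>0$ there is a constant $C$ with the following property. For all small $\varepsilon$ there is a random map $g_\varepsilon$, always $\eta$-close to $g$ in $C^1$ near $\mathcal C$, such that
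$$\mathbf E\int_{\mathcal C}|u\circ g_\varepsilon-u|\,d\zeta\le C\mathfrak d_2 .$$

For small $\eta$ the maps $g_\varepsilon$ are injective and have Jacobians bounded below. So compositions and inverses of attainable maps are attainable. By the definition, so are their $C^1$-limits. Right kicks are attainable by Lemma 5.2.

We now show that the pumps produce further attainable maps. Fix a pump $k$, and let $\theta^0$ be its solution coded by the zero word. Then $\theta_b^0(t+T)=\theta_b^0(t)+\alpha$ modulo $2\pi$, where $\alpha=\alpha(E)$ does not depend on $b$.

Let $\vartheta$ be the solution coded by $\dots0001000\dots$. Normalize it, by a time shift and a rotation, so that $\vartheta-\theta^0\to0$ modulo $2\pi$ as $t\to+\infty$. The functions
$$\varphi_b(t)=e^{i(\vartheta_b(t+T)-\alpha)}-e^{i\vartheta_b(t)}$$
decay exponentially as $t\to\pm\infty$. So $\hat\varphi_b(E,\nu)=\int\varphi_b(t)e^{i\nu t}dt$ is smooth, and is analytic in $\nu$.

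For $b=1,3$ these functions do not vanish identically. Indeed, if $\varphi_1\equiv0$, then $e^{i(\vartheta_1-\theta_1^0)}$ is periodic and tends to $1$, so $\vartheta_1=\theta_1^0$. The equation of motion of the first rotor then gives $\sin(\theta_1^0-\vartheta_2)=\sin(\theta_1^0-\theta_2^0)$. By analyticity and Lemma 4.1(iii), $\vartheta_2=\theta_2^0$. Conservation of momentum gives $\vartheta=\theta^0$, which is false. The case $b=3$ is the same.

Let $(q^\pm,P^\pm)$ be the relays to the right and to the left of the pump. Let $c^\pm>0$ be their coupling constants with the pump in $K_1^*$. Put $b^-=1$, $b^+=3$, $\nu^\pm=\Pi/3-P^\pm$, and
$$w^\pm=c^\pm e^{i(\psi-q^\pm-\nu^\pm\tau)}\,\hat\varphi_{b^\pm}(E,\nu^\pm),$$
$$W_k=\operatorname{Re}(w^-+w^+),\qquad W_k'=\operatorname{Re}\sum_\pm w^\pm e^{-i(\alpha+\nu^\pm T)} .$$

**Lemma 6.2.** *The local Hamiltonian flows of $W_k$ and $W_k'$ are attainable.*

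*Proof.* Consider $U=D_k^{-1}S_kD_kS_k^{-1}$, and treat $a$ in $K_0+aK_1$ as an independent parameter.

**Step 1: $U$ is the identity for $a=0$.** In this case the units do not interact and the leaf is a product. The maps $S_k$ and $D_k$ act only on the four-dimensional factor of pump $k$. They preserve its energy and momentum and commute with the two flows that these functions generate. These flows form an abelian group, which acts transitively on each joint level surface of the factor. So on each such surface both maps are translations by elements of this group, and they commute.

By (H3) and (4.4), it follows that on compact sets
$$U=\mathrm{id}+a\,(Y+o(1))\quad\text{in }C^1, \tag{6.1}$$
uniformly in the random choices. Here $Y=\partial_aU|_{a=0}$ is calculated for $K_*+aK_1^*$ and the zero word.

**Step 2: calculation of $Y$.** The leaf of the zero word covers a compact normally hyperbolic manifold. The map $D_k$ is the deck transformation
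$$D:(\tau,\psi)\mapsto(\tau+T,\psi-\alpha),$$
and $S_k$ is a scattering map of this manifold.

We use the first-order formula of [DLS]. In a symplectic parametrization of the manifold,
$$S_k=\big(\mathrm{id}+aX_{\mathcal M}+O(a^2)\big)\circ S_k|_{a=0},$$
where, up to a sign convention,
$$\mathcal M(\zeta)=\int_{-\infty}^0\big(K_1^*(y)-K_1^*(x_-)\big)dt+\int_0^\infty\big(K_1^*(y)-K_1^*(x_+)\big)dt .$$
Here $x_+$ is the unperturbed orbit of $\zeta$, $y$ is the connecting orbit that ends at $\zeta$, and $x_-$ is its backward asymptote.

At $a=0$ the two maps commute, so $Y=X_{\mathcal M\circ D-\mathcal M}$. A change of parametrization conjugates $U$ by a map $\mathrm{id}+O(a)$ and does not affect $Y$.

Replacing $\zeta$ by $D\zeta$ leaves the orbits $x_\pm$ unchanged. On $y$ it replaces $\vartheta_b(\tau+t)$ by $\vartheta_b(\tau+t+T)-\alpha$. Therefore
$$\mathcal M\circ D-\mathcal M=\sum_\pm c^\pm\operatorname{Re}\Big(e^{i(\psi-q^\pm)}\int\varphi_{b^\pm}(\tau+t)e^{i\nu^\pm t}dt\Big)=W_k .$$

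**Step 3: iteration.** By (6.1), $U^{\lfloor t/a\rfloor}$ converges in $C^1$ to the time-$t$ map of $\pm W_k$. The intermediate iterates have Jacobians bounded above and below. By Lemma 5.2 each iterate contributes $C\varepsilon^{-1}\mathfrak d_1$, so the total is $C\mathfrak d_2$.

The same argument for $D_k^{-1}UD_k$ gives the flow of $W_k\circ D=W_k'$. ∎

The $2m$ frequencies $\nu^\pm$ are independent linear functions of the actions. So we can choose a small open coordinate cube $O\subset\mathcal Z^\circ$ on which none of the functions $w^\pm$ vanishes. We take $O$ so small that the logarithms used below are single-valued.

**Lemma 6.3.** *The local flow of every Hamiltonian in $C^\infty(O)$ is attainable.*

*Proof.* Let $\mathfrak g\subset C^\infty(O)$ be the set of Hamiltonians whose local flows are attainable. By the product formulas for sums and commutators of flows, it is a closed Lie algebra. It contains all $W_k$ and $W_k'$, and all functions of relay $m$ and the handle.

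Let $\mathfrak a$ be the set of functions $v$, independent of the handle, such that $hv\in\mathfrak g$ for every function $h$ of the handle. It is a closed linear subspace of $\mathfrak g$ and contains all functions of relay $m$. It is stable under brackets with any element of $\mathfrak g$ that is independent of the handle. Moreover,
$$\{hv,h'v'\}=\{h,h'\}vv'+hh'\{v,v'\},$$
and every function of the handle can be written as $\{h,h'\}$. So $\mathfrak a$ is stable under products. By polynomial approximation it contains all smooth functions of its elements. Below we allow complex linear combinations.

Suppose that $\mathfrak a$ contains the coordinates $(q^+,P^+)$ of relay $k$. Taking one and two brackets of $W_k$ and $W_k'$ with $P^+$, we find that $w^+$ and $w^+e^{-i(\alpha+\nu^+T)}$ belong to $\mathfrak a$. Hence $\alpha+\nu^+T\in\mathfrak a$. Its bracket with $q^+$ gives $T(E)$. Since $T'\ne0$, we obtain $E$, then $\nu^+$, and then $\Pi$.

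Now $w^+$ gives $\psi-q^+-\nu^+\tau$. Its bracket with $q^+$ gives $\tau$, and then we obtain $\psi$.

Brackets of $W_k$ and $W_k'$ with $\Pi$ now give $w^-$ and $w^-e^{-i(\alpha+\nu^-T)}$. From these we obtain $\nu^-$, $P^-$ and $q^-$.

By descending induction on $k$, $\mathfrak a$ contains all coordinates other than those of the handle. So $\mathfrak g$ contains all polynomials, and $\mathfrak g=C^\infty(O)$. ∎

Attainable maps are realized only approximately, while $u$ is known to be continuous only at the scale $\sigma$. The next lemma bridges the two scales. Fix a cube $O_1$, concentric with $O$ and ten times smaller, and let $O_2$ be its double. Put
$$\Theta(\delta)=\mathbf E\int_{O_1}\operatorname{av}_{|v|\le\delta}|u(\zeta+v)-u(\zeta)|\,d\zeta .$$
Let $g,g'$ be random maps into $O_1$ with $|g-g'|\le\delta$, whose image measures have densities at most $L$. As in (3.2),
$$\mathbf E\int|u\circ g-u\circ g'|\le2^{6m+5}L\,\Theta(\delta). \tag{6.2}$$

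**Lemma 6.4.** *There is a small $\rho>0$, independent of $\varepsilon$, such that $\Theta(\rho)\le C\varepsilon^{-1}\mathfrak d_2$.*

*Proof.* Below $C_0\ge2$ denotes constants that depend only on the dimension. Take a large $\Lambda$, and then $\rho$ such that $\Lambda\rho$ is much smaller than the side of $O_1$.

Fix a coordinate vector $\mathbf e$ and partition $O_2$ into cubes of side $\rho$. On the triple of each cube take an affine symplectic map that contracts $\mathbf e$ by the factor $2\Lambda$ and expands the conjugate direction by the same factor. The images are small congruent boxes, of total volume at most $C_0|O_1|$. So we can choose the translations to place them well inside $O_1$ with multiplicity at most $C_0$.

Each of these maps is a composition of a translation to the centre of $O$, a linear hyperbolic map, and another translation. By Lemma 6.3 it is attainable. Choose approximations $g_\varepsilon$ so accurate that their Jacobians exceed $1/2$, that $|\partial_{\mathbf e}g_\varepsilon|\le1/\Lambda$, and that their images still have multiplicity at most $C_0$.

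If $|t|\le\Lambda\delta\le\rho$, the points $g_\varepsilon(\zeta+t\mathbf e)$ and $g_\varepsilon(\zeta)$ are $\delta$-close. By (6.2),
$$\mathbf E\int_{O_2}|u(\zeta+t\mathbf e)-u(\zeta)|\,d\zeta\le C_0\Theta(\delta)+C_\Lambda\mathfrak d_2 .$$
Summing over the coordinate directions, we get
$$\Theta(\Lambda\delta)\le C_0\Theta(\delta)+C_\Lambda\mathfrak d_2,\qquad\Lambda\delta\le\rho . \tag{6.3}$$

Since $C_0$ does not depend on $\Lambda$, we may take $\Lambda=C_0^N$. By (5.2) and Lemma 4.3(i), $\Theta(\delta)\le C\mathfrak d_2$ for $\delta\le c\sigma$. We reach the scale $\rho$ after $|\log\sigma|/\log\Lambda+O(1)$ applications of (6.3). The accumulated factor is $C\sigma^{-1/N}=C\varepsilon^{-1}$. ∎

## 7. The lower bound

**Theorem 7.1.** *Let $N\ge N_0$, $\varepsilon\le\varepsilon_0(N)$ and $\gamma\in[\varepsilon,1]$. For every $f\in L^1(\mu)$,*
$$\mathfrak d(f)\ge\varepsilon^{5\sqrt N+12}.$$

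*Proof.* Let $g$ be the left kick by $h=\rho/2$. For small $\varepsilon$, the map $S_g$ is close to a translation by $h$, so it moves points by at most $\rho$. Apply (6.2) and Lemma 6.4 on the cube concentric with $O_1$ and half its size. This gives
$$\mathbf E\int|u\circ S_g-u|\,d\zeta\le C\varepsilon^{-1}\mathfrak d_2 .$$
Comparing with (5.1), we obtain $\varepsilon\le C\varepsilon^{-1}\mathfrak d_2+C\varepsilon^2$. Hence
$$\mathfrak d(f)+\varepsilon^{N/3}\ge c\,\varepsilon^{4m+3r+8}\ge c\,\varepsilon^{5\sqrt N+11}.$$
For large $N$ and small $\varepsilon$ the assertion follows. ∎

**Theorem 7.2.** *Let $N\ge N_0$, $\varepsilon\le\varepsilon_0(N)$ and $\gamma\in[\varepsilon,1]$. Then $\mathbf E\,Q(t)^2\ge\varepsilon^{11\sqrt N}t$ for all $t\ge1$. Consequently (1.4) holds.*

*Proof.* Let $\mathcal L$ be the generator of (1.1) in $L^2(\mu)$. The quadratic form $\mathcal D(f)=-\langle f,\mathcal Lf\rangle$ is non-negative. Put $f_s=\int_0^se^{s'\mathcal L}J\,ds'$, so that $\partial_sf_s=\mathcal Lf_s+J$. Since $\frac d{ds}\mathbf E\,Q(s)^2=2\langle J,f_s\rangle$, we have
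$$\mathbf E\,Q(t)^2=\|f_t\|^2+2\int_0^t\mathcal D(f_s)\,ds .$$

Put $G=\mathbf E\,Q(t)^2/t$ and $f=t^{-1}\int_0^tf_s\,ds$. By convexity, $\mathcal D(f)\le G/2$. Also $\mathcal Lf+J=f_t/t$, and this function has norm at most $\sqrt G$. The Dynkin martingale of $f$ has second moment $2s\mathcal D(f)$ at time $s$. Therefore
$$\mathfrak d(f)\le\sqrt{2G}+2\sqrt G .$$
By Theorem 7.1, $G\ge\varepsilon^{10\sqrt N+24}/16\ge\varepsilon^{11\sqrt N}$. Together with Theorem 2.3 this gives (1.4). ∎

Theorem 7.1 also has a purely deterministic consequence.

**Corollary 7.3.** *Let $N\ge N_0$ and $\varepsilon\le\varepsilon_0(N)$. If $v\in L^1(\mu)$ is smooth and depends only on the sites $2,\dots,N-1$, then*
$$\|J-\{H,v\}\|_{L^1(\mu)}\ge\tfrac12\varepsilon^{5\sqrt N+12}.$$

*Proof.* The baths do not act on $v$. Hence $\mathfrak d(-v)\le2\|J-\{H,v\}\|_{L^1(\mu)}$. ∎

The marginal of the Gibbs measure of a longer free chain on $N$ consecutive sites is $\mu$. So, for large $l$, a local function whose time derivative equals the current up to $O(\varepsilon^l)$ must have range at least $cl^2$.

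## Appendix A. Proof of Lemma 3.1

Let $x(s)=(q(s),p(s))=\Phi_H^sx$. For $j=1,N$ write $\beta_j=b_j+\xi_j$, where
$$b_j(s)=\sqrt{\gamma/2}\int_0^sp_j(s')\,ds'.$$
The shift $b$ cancels the friction along $x(s)$, and it is bounded in the Cameron–Martin space.

Put $X_j-x_j=\sqrt\gamma\,\varepsilon^{d(j)}(u_j,v_j)$. Then
$$du_j=v_j\,ds,\qquad dv_j=G_j(s,u)\,ds+\mathbf 1_{j\in\{1,N\}}\big(-\gamma v_j\,ds+\sqrt2\,d\xi_j\big),$$
with $G(s,0)=0$. The forces are $O(\varepsilon)$ and $|d(j\pm1)-d(j)|\le1$, so the first and second $u$-derivatives of $G$ are uniformly bounded. Thus the map $\xi\mapsto(u,v)$, between spaces of continuous paths on $[0,2]$, vanishes at $0$ and has uniformly bounded first and second derivatives.

As $\varepsilon\to0$, the linear part of $G_j$ tends to
$$-\sum\cos\big(q_j(s)-q_i(s)\big)\,u_i .$$
Here the sum is over the neighbours $i$ of $j$ with $d(i)<d(j)$, and $q(s)=q+ps$.

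This limiting linear system is controllable. Indeed, take a solution of the adjoint system that annihilates the reachable set, and let $a_j$ be its component dual to $v_j$. Then $a_1=a_N\equiv0$. If $a_i\equiv0$, the adjoint equation at site $i$ gives $\cos(q_j-q_i)\,a_j\equiv0$ for the next site $j$ towards the middle. Since $p_j\ne p_i$, the cosine has isolated zeros, and so $a_j\equiv0$. Hence the adjoint solution vanishes.

The parameters $(x,t,\gamma)$ lie in the compact set $\mathcal C\times[1,2]\times[0,1]$. So it suffices to work near one value of them. There is then a $2N$-dimensional subspace $\mathcal Y$ of the Cameron–Martin space on which the derivative at $0$ of $\xi\mapsto(u,v)(t)$ has a uniformly bounded inverse for small $\varepsilon$.

Split $\xi=\xi'+\xi''$ into independent Gaussian parts, with $\xi'\in\mathcal Y$. For any fixed $\eta>0$, the event $\|\xi''\|_\infty\le\eta$ has probability bounded below, by the Cameron–Martin formula. Let $\eta$ be small. On this event the inverse function theorem shows that $\xi'\mapsto(u,v)(t)$ maps a fixed ball diffeomorphically, with bounded Jacobian, onto a set that contains a fixed cube about $0$. The density of $\xi'$ is bounded below on this ball. This gives the required lower bound for the law of $X(t)$.

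On the same event $(u,v)$ is bounded on $[0,2]$. Since $d(n),d(n+1)\ge n-1$, we have $J(X(s))-J(x(s))=O(\varepsilon^n)$. Integration gives the estimate for $Q(t)$. ∎

## Appendix B. On horseshoes of almost full dimension for three rotors

Here we prove Lemma 4.1.

**Step 1: the standard map.** On the cylinder consider the map
$$v'=v-G\sin\phi,\qquad\phi'=\phi+v', \tag{B.1}$$
with $G$ large. Put $\Sigma=\mathbb Z\cap[-G/100,G/100]$, and for $s\in\Sigma$ define the disjoint boxes
$$\{|\phi|\le1,\ |v-\phi-2\pi s|\le1\}.$$
Orbits that visit the boxes $s_t$, $t\in\mathbb Z$, correspond to solutions of
$$\phi_t=\arcsin\frac{2\pi(s_t-s_{t+1})-\phi_{t+1}+2\phi_t-\phi_{t-1}}{G}.$$
The right-hand side is a contraction of $[-1,1]^{\mathbb Z}$ into $[-\pi/6,\pi/6]^{\mathbb Z}$. So there is exactly one such orbit for each sequence.

Since $G\cos\phi\ge G/2$ in the boxes, these orbits form a locally maximal hyperbolic set. This set persists under $C^1$-small perturbations, and on it the derivatives of the perturbed map and of its inverse are at most $3G$. We fix $G$ so large that
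$$\log|\Sigma|>(1-\kappa/2)\log(4G).$$

**Step 2: the separatrix map.** Take $A=1/2$, $x=q_1-q_2$ and $\phi=q_3-(q_1+q_2)/2$. In terms of the conjugate momenta $y$ and $Y$,
$$E=y^2+\tfrac12\cos x+\tfrac34Y^2+B\cos(\phi+x/2).$$
For $B=0$ the pendulum has the separatrix $x(t)=4\arctan e^t$, with exponent $1$. Along it $\dot\phi=\Omega:=\sqrt{3(E-1/2)}$, if $Y>0$.

To first order in $B$, the pendulum energy changes along the separatrix by
$$B\operatorname{Im}\Big(e^{i\phi(0)}\int\tfrac12\dot x\,e^{ix/2}e^{i\Omega t}dt\Big).$$
The integral is the Fourier transform of a non-zero, exponentially decaying function. So it is non-zero for all $\Omega$ outside a discrete set.

On an energy level we use $\phi$ as time. By Moser's theorem [M] (see also [TZ, Ch. 4]), near the hyperbolic periodic orbit there are canonical coordinates $(\xi,\eta)$ in which the reduced Hamiltonian depends only on $u=\xi\eta$. They are periodic in $\phi$ and analytic in all variables, including $B$ and $E$. We orient them so that the separatrix leaves along $\xi>0$ and returns along $\eta>0$.

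Fix a small $\delta>0$. The passage from the section $\xi=\delta$ to the section $\eta=\delta$ is analytic, and it preserves $u$ when $B=0$. The passage from $\eta=\delta$ back to $\xi=\delta$ takes $\phi$-time $(\Omega+O(u+B))\log(\delta^2/u)$. After a shift of $\phi$, the return map is therefore
$$u'=u+Bb\sin\phi+O(Bu+B^2),$$
$$\phi'=\phi+\phi_*+O(u+B)+\big(\Omega+O(u'+B)\big)\log(\delta^2/u'),$$
with constants $b>0$ and $\phi_*$, and with analytic remainders.

Put $u=u_0e^{-v/\Omega}$, where $u_0=Bb\Omega/G$. Let $B\to0$ along a sequence for which $\phi_*+\Omega\log(\delta^2/u_0)\in2\pi\mathbb Z$. For large $\Omega$, the return map converges in $C^1$ on the boxes of Step 1 to
$$e^{-v'/\Omega}=e^{-v/\Omega}+(G/\Omega)\sin\phi,\qquad\phi'=\phi+v' .$$
As $\Omega\to\infty$, this map tends to (B.1). We fix a large $\Omega$ outside the discrete set above, and then take a small $B$ in the sequence. Step 1 then gives the hyperbolic set.

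Changing $E$ by at most $c/|\log B|$ changes the rescaled map by $O(c)$ in $C^1$. So the set persists on an energy interval of this length, which proves (i).

**Step 3: the remaining properties.** All return times equal $|\log B|+O(1)$. Hence the ratio of their upper bound $T_+$ to their lower bound $T_-$ tends to $1$ as $B\to0$. Property (ii) follows with $\lambda=\log(4G)/T_-$.

On the orbit coded by the zero word, the increment of $\phi$ over a period lies in $\pi\mathbb Z$, so it does not depend on $E$. On this orbit $\dot\phi=\Omega(E)+O(B)$. Since $c/|\log B|\gg B$, the period $T(E)$ is not constant. We shrink the interval so that $T'\ne0$ on it. Both $q_1-q_2$ and $q_2-q_3$ wind around the circle along this orbit, and (iii) follows.

All these properties survive small changes of $A$ and $B$, after slightly increasing $\lambda$ and $T_+$. ∎
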